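\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\step}[2]{\medskip\textbf{STEP #1: #2.}}
\allowdisplaybreaks

\begin{document}

\title{\Large\textbf{\textsc{Finite Time Mixing for Smooth Solutions of the Unforced Incompressible Porous Media Equation}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}
{\footnotesize We study the Incompressible Porous Media equation, the endpoint $\alpha=0$ of the fractional Stokes-Transport system, on the torus in dimension $d\geq3$ and with no force. We construct smooth solutions that send all but an arbitrarily small fraction of their $L^2$ norm to infinite frequency at the first singular time. As a consequence, there are smooth initial data for which no weak solution conserves the $L^2$ norm. The solution is an infinite cascade of gravitational fingers whose amplitude does not decay from one generation to the next.}

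\paragraph*{\small 2020 Mathematics Subject Classification:}{\footnotesize 35Q35 (primary); 35B44, 35Q49, 76F25, 76S05 (secondary).}

\paragraph*{\small Keywords:}{\footnotesize Porous Media, Stokes-Transport System, Mixing, Blow-Up, Hydrostatic Limit.}

\section{Introduction}

This article is concerned with the Incompressible Porous Media (IPM) equation
\begin{equation}\label{IPM}
\begin{cases}
(\p_t+u\cdot\nabla)\rho=0\\
u+\nabla p=\rho g\\
{\rm div}(u)=0,
\end{cases}
\end{equation}
set on $\T^d=(\mathbb R/2\pi\mathbb Z)^d$, with $g=e_d$. The velocity is $u=\P(\rho g)$, where $\P$ is the Leray projection. It is the image of $\rho$ by the multiplier
\[
m(\xi)=g-\frac{\xi_d\,\xi}{\xi\cdot\xi}.
\]
Replacing $u$ by $(-\Delta)^{\alpha/2}u$ in the second equation gives the fractional Stokes-Transport system, which Cobb \cite{Cobb} studied in order to isolate the difficulties of the case $\alpha=0$.

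The weak solutions of \cite{Cobb} are built on the conservation of Lebesgue norms, and it is noted there that these norms might decay once regularity is lost. We ask whether the dynamics can force such a decay, starting from a smooth datum. This is the cascade that Onsager envisioned for ideal fluids.

\subsection{Broader Context: Singularities and Conservation Laws}

For $\alpha\geq1$, regular solutions are global \cite{Cobb}. For $\alpha=0$, singularities were found by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} with a smooth source (see also \cite{ABC}), and then with no source by Zheng \cite{Zheng} and Dai \cite{Dai}, following the construction \cite{OAI} for the Euler equations. These singularities are made of localized layers whose amplitudes tend to zero, and they leave the conservation laws intact. In \cite{Zheng} for instance, the density converges at the singular time in $C^\eta$ for all $\eta<1$.

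Non-conservative solutions of \eqref{IPM} are known from convex integration \cite{CFG,Sz,IV,Zhao}. They are rough and non-unique, so their loss of norm is chosen rather than dictated by the initial datum. Finally, finite time mixing is classical for \textsl{passive} scalars \cite{Dep,ACM}, where the velocity is free to be designed.

\subsection{Presentation of the Main Results}

\subsubsection{Finite Time Mixing}

\begin{thm}\label{t:main}
Consider $d\geq3$ and $\varepsilon_0>0$. There exists a nonzero solution $\rho\in C^\infty([0,1[\times\T^d)$ of \eqref{IPM}, with datum $\rho_{\rm in}$, and a function $\rho_*\in L^\infty$ such that
\[
\rho(t)\rightharpoonup\rho_*\ \text{ in }L^2\text{ as }t\to1^-,\qquad\|\rho_*\|_{L^2}\leq\varepsilon_0\|\rho_{\rm in}\|_{L^2}.
\]
\end{thm}

Since $\|\rho(t)\|_{L^2}$ is constant for $t<1$, nearly all of it escapes to infinite frequency. To our knowledge, this is the first smooth solution of an unforced incompressible fluid equation that loses its conserved $L^2$ norm at the first singular time. The theorem does not cover $d=2$ or $0<\alpha<1$.

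\subsubsection{Non-Existence of Conservative Solutions}

Weak solutions in $L^\infty(L^2)$ are identified with their weakly continuous representatives.

\begin{cor}\label{c:main}
Let $\rho_{\rm in}\in C^\infty$ be as above, with $\varepsilon_0<1$.
\begin{enumerate}[(i)]
\item Any weak solution with datum $\rho_{\rm in}$ whose $L^2$ norm never exceeds $\|\rho_{\rm in}\|_{L^2}$ equals $\rho_*$ at $t=1$. In particular, no weak solution conserves the $L^2$ norm on $[0,1]$, and none is a rearrangement of $\rho_{\rm in}$ at every time.
\item Let $\nu_n\to0$ be nonnegative and let $T_n$ be uniformly bounded Fourier multipliers whose symbols tend to $1$. Let $\rho_n$ be weak solutions, with the same datum and the same $L^2$ bound, of
\[
\p_t\rho_n+{\rm div}(\rho_nu_n)=\nu_n\Delta\rho_n,\qquad u_n=T_n\P(\rho_ng).
\]
Then $\rho_n(1)\rightharpoonup\rho_*$, and no subsequence converges in $C^0([0,1];L^2)$.
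\end{enumerate}
\end{cor}

Point (ii) covers the regularization of the velocity used in \cite{Cobb}, the limit $\alpha\to0^+$ and vanishing diffusion. We do not claim that the diffusive dissipation stays bounded from below.

\subsubsection{Ideas of the Proof}

A plane wave $W(k\cdot x)$ with $k_3>0$ is a steady state, and it is unstable where $W'<0$. There we let much thinner, nearly vertical fingers grow. They obey a hydrostatic equation, and we find a solution of it that transfers a fraction $1-O(\e)$ of the variance to the fingers. These then form a new plane wave, which is unstable on a fraction $1-O(\e)$ of the volume, and we repeat with a summable sequence of $\e$.

Three difficulties arise. First, a wave of amplitude one amplifies errors violently. The growth is however governed by $\nabla^2p$, hence by $\p_3\rho$ alone, as in the directional criterion of \cite{Cobb}. For nearly vertical fingers it is beaten by the accuracy of an analytic expansion. Second, the fingers must end up almost exactly parallel, which we obtain by a shooting argument. Third, each generation must be present from the start as a minute seed. In \cite{Zheng,Dai,OAI}, the past of a seed is controlled by a one-sided bound on $\nabla^2p$, obtained by making the unstable layers thin. Mixing requires the opposite. We use instead the fact that the mean flux of a seed varies slowly along the fingers that carry it.

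The idea of amplifying each layer by the previous one is due to \cite{CMZ}. The displacement formulation in Section \ref{s:exact} and identity \eqref{ray} are used in \cite{Zheng,Dai}, and the underlying ray equations go back to \cite{FV,LH}. The hydrostatic model is that of \cite{Woo,MO}, and a relation between IPM and the Toda flow appears in \cite{KM}. Our analytic iterations follow Nishida \cite{Nis} and Neishtadt \cite{Nei}.

\subsubsection{Outline of the Paper}

Section \ref{s:exact} reduces the problem to finding approximate solutions. Sections \ref{s:toda} and \ref{s:stab} construct the hydrostatic solution and prove its stability. Sections \ref{s:growth} and \ref{s:seed} make up the inductive step, and Section \ref{s:end} concludes. An Appendix gathers three lemmas on holomorphic functions.

\subsubsection{Notation}

\begin{itemize}
\item We take $d=3$. The case $d>3$ follows by adding horizontal variables on which nothing depends.
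\item $C$ denotes absolute constants. Dot products are complex bilinear.
\item For a function of an angle $\theta$, we note $\bar f$ its mean, $\tilde f=f-\bar f$, and $\p_\theta^{-1}\tilde f$ the primitive with mean zero. We set $\{f,f'\}=f_\theta f'_z-f_zf'_\theta$.
\item Cut-off functions are rescalings of fixed Gevrey functions.
\end{itemize}

\section{From Approximate to Exact Solutions}\label{s:exact}

\begin{prop}\label{p:exact}
For $j\geq4$ there is a $C_j$ with the following property. Consider a function $\rho^a$ on $[t_-,t_+]\times\T^3$, where $t_+-t_-\leq1$, with velocity $u^a$, pressure $p^a$ and error $f=(\p_t+u^a\cdot\nabla)\rho^a$. Assume that $E\geq2$ and
\begin{gather*}
\|\rho^a\|_{L^\infty(H^{j+9})}\leq E,\qquad\int_{t_-}^{t_+}\|\nabla^2p^a\|_{L^\infty}\,dt\leq\log E,\\
\eta:=\|f\|_{L^\infty(H^{j+9})}+\|\rho_+-\rho^a(t_+)\|_{H^j}\leq E^{-3C_j}.
\end{gather*}
Then the solution of \eqref{IPM} with $\rho(t_+)=\rho_+$ exists on $[t_-,t_+]$ and $\|\rho-\rho^a\|_{L^\infty(H^j)}\leq E^{C_j}\eta$.
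\end{prop}

\begin{proof}
Constants depend on $j$ here. By approximation we may take $\rho_+$ smooth. Set $\varrho=\rho-\rho^a$ and $v=\P(\varrho g)$, and work as long as $\|\varrho\|_{H^j}\leq1$.

\step{1}{the linearized equation} Let $D_t=\p_t+u\cdot\nabla$ and $\mc Lh=D_th+\P(hg)\cdot\nabla\rho$. Define a divergence free field by $D_t\xi-\xi\cdot\nabla u=\P(hg)$ and $\xi(t_+)=0$, and set $h_1=h+\xi\cdot\nabla\rho$. Then
\[
D_th_1=\mc Lh,\qquad D_t\xi+(\nabla^2p)\xi+\nabla\pi=h_1g
\]
for some $\pi$. Energy estimates give $\|h\|_{L^\infty(L^2)}\leq E^C(\|h(t_+)\|_{L^2}+\|\mc Lh\|_{L^1(L^2)})$.

\step{2}{derivatives} Let $X$ be the flow of $u^a$ and $b=\rho^a\circ X$. We have $\dot X=bg-\nabla p^a(X)$ and $\dot b=f(X)$, a system with Lipschitz constant $C+\|\nabla^2p^a\|_{L^\infty}$. So $X$ and $X^{-1}$ are bounded by $E^C$ in $C^{j+4}$. The fields $Z_i=(\p_iX)\circ X^{-1}\cdot\nabla$ commute with $\p_t+u^a\cdot\nabla$ and define the Sobolev norms up to factors $E^C$. Since $D_t\varrho+v\cdot\nabla\rho^a=-f$,
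\[
\mc LZ^\beta\varrho=-Z^\beta f-[Z^\beta,v\cdot\nabla]\varrho-[Z^\beta,\nabla\rho^a\cdot\P g]\varrho+\P(gZ^\beta\varrho)\cdot\nabla\varrho.
\]
The second commutator is of order $|\beta|-1$, and vanishes if $\beta=0$. The other terms are bounded in $L^2$ by $E^C(\eta+\|\varrho\|_{H^j}^2)$. Induction on $|\beta|\leq j$ gives $\|\varrho\|_{L^\infty(H^j)}\leq E^C(\eta+\|\varrho\|_{L^\infty(H^j)}^2)$, and we conclude by continuity.
\end{proof}

\section{A Hydrostatic Solution}\label{s:toda}

Thin fingers, with transverse variable $\theta$ and longitudinal variable $z$, formally obey
\begin{equation}\label{hydro}
\p_sR+\{\p_\theta^{-1}\tilde R,R\}=0.
\end{equation}
The trajectories preserve area and satisfy $\dot z=\tilde R$. The nonlinearity preserves the space of functions $R=c+a\cos\theta$, on which \eqref{hydro} is the dispersionless Toda system
\begin{equation}\label{toda}
c_s+aa_z=0,\qquad a_s+ac_z=0.
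\end{equation}

\begin{prop}\label{p:toda}
For small $\e>0$ and $\gamma=\e^C$, there is an interval $I\subset\T$, a smooth solution $(\mf c,\mf a)$ of \eqref{toda} on $]-\infty,0]\times I$ and a smooth $h:\T\to[\gamma,2]$ with $h-1$ odd, such that the following holds. Define
\begin{equation}\label{W}
W(\theta)=\cos\Theta,\qquad\text{where }\theta=\Theta+\p_\Theta^{-1}(h-1).
\end{equation}
\begin{enumerate}[(i)]
\item We have $0\leq\mf a\leq1$ and $\gamma\leq-\mf c_z\leq1/\gamma$. The function $\mf a$ vanishes within $\gamma$ of the ends of $I$, and $\frac1{2\pi}\int_I\mf a(0)^2\,dz\geq1-C\e$.
\item For $j\geq1$, $\ \|h\|_{C^j}+e^{-\gamma s/4}\|(\mf a(s),\mf c(s)-W)\|_{C^j(I)}\leq\exp((j/\e)^C)$.
\item $\int_{-\infty}^0\|\mf a\|_{C^2}\,ds\leq\e^{-C}$.
\end{enumerate}
\end{prop}

As $h-1$ is odd, $W$ has the same distribution as the cosine. Its mean is $0$ and its mean square is $1/2$.

\begin{proof}
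The functions $c_\pm=c\pm a$ solve $D_\pm c_\pm=0$, with $D_\pm=\p_s\pm a\p_z$. We solve backward from $s=0$.

\step{1}{the final state} For $z=4(1-3\e)v$ and $v\in[\e,\frac\pi2-\e]$, set
\[
c_+=1-\frac{\e^4}{\cos^2v},\qquad c_-=-1+\frac{\e^4}{\sin^2v}.
\]
Here $a\geq1-2\e^2$, which gives the integral bound in (i). To the left, we add an interval of length $\e^{10}$ on which both slopes are brought to $-\e^{-2}$ while staying below $-\e^5/C$. We then add an interval of length $\e^7$ on which $\p_zc_+=-\e^{-2}$, while $a$ is nondecreasing and vanishes on the left half. We proceed symmetrically on the right, and call $I$ the whole interval. Note that $|I|<2\pi$ and $|c_\pm|\leq1-\e^4/2$.

Let $\nu(x)\,dx$ be the image of $dz\,d\theta/2\pi$ by $c+a\cos\theta$. For $D>\e^4$, the substitution $\sin v$ gives
\[
\int_0^{\pi/2}\big(D-\e^4/\cos^2v\big)_+^{-1/2}\,dv=\frac\pi{2\sqrt D}.
\]
So the central interval contributes to $\nu(x)$, for $x\geq0$,
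\[
\frac1\pi\int(c_+-x)_+^{-1/2}(x-c_-)^{-1/2}\,dz\leq\frac{2(1-3\e)}{\sqrt{(1-x)(1+x-2\e^2)}},
\]
and symmetrically for $x\leq0$. The intervals of length $\e^{10}$ contribute $O(\e^{5/2})$. The outer ones contribute $O(\e^2)$, since there $\p_z(c+a\cos\theta)\leq-\e^{-2}$. Hence
\begin{equation}\label{nu}
\nu(x)\leq(2-\e)(1-x^2)^{-1/2}.
\end{equation}

\step{2}{global existence} The slopes $G_\pm=-\p_zc_\pm$ solve $D_\pm G_\pm=\frac12G_\pm(G_\pm-G_\mp)$. Backward in time, the maximum principle keeps them in $[\gamma,1/\gamma]$. The solution is thus global, and $a(s)\leq e^{\gamma s}a(0)$ has a fixed support.

\step{3}{decay of derivatives} Where $a>0$, we may use $(c_+,c_-)$ as local coordinates, with $\p_{c_\mp}=\mp D_\pm/(2aG_\mp)$. The functions $y_\pm=1/G_\pm$ then solve the linear system
\[
\p_{c_-}y_+=\p_{c_+}y_-=\frac{y_--y_+}{4a}.
\]
This system commutes with $\p_{c_+}+\p_{c_-}$. So, with $Y=a_z^2/a$, the functions
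\[
y_\pm'=(\p_{c_+}+\p_{c_-})y_\pm=\frac{\p_zG_\pm}{G_\pm^3}\pm\frac Y{G_\pm^2G_\mp}
\]
solve $D_\pm y'_\pm=\frac12G_\mp(y'_\pm-y'_\mp)$. At $s=0$ we have $Y\leq2\|a_{zz}\|_{L^\infty}$, so $|y'_\pm|\leq\e^{-C}$ for all $s\leq0$ by the maximum principle. Therefore
\[
\Big|2a_{zz}-\Big(\frac{G_+}{G_-}+\frac{G_-}{G_+}\Big)Y\Big|\leq Y_0:=\e^{-C}.
\]
Now $Y_z=(a_z/a)(2a_{zz}-Y)$. If $Y>Y_0$ at some point, then $Y$ would keep increasing in the direction in which $a$ increases, and $a$ could not have compact support. So $Y\leq Y_0$, whence $|a_{zz}|\leq\e^{-C}$ and $\int\|a_z\|_{L^\infty}\,ds\leq\e^{-C}$.

Next, $G^j_\pm=\p_z^jG_\pm$ solves
\[
D_\pm G^j_\pm=\mp(j+1)a_zG^j_\pm+\tfrac12G_\pm(G^j_\pm-G^j_\mp)\mp\sum_{i=2}^j\tbinom{j+1}i\p_z^ia\;G^{j+1-i}_\pm.
\]
By the maximum principle, its supremum $m_j$ on $[s,0]\times I$ satisfies
\[
m_j\leq e^{j\e^{-C}}\Big((j/\e)^{Cj}+|s|\max_{0<i<j}m_im_{j-i}\Big).
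\]
Thus $m_j\leq(1+|s|)^j\exp((j/\e)^C)$. Interpolation with the decay of $a$ gives (ii) for $a$, and then (iii). As $c_s=-aa_z$, the function $c$ converges at the same rate to a decreasing function $P$.

\step{4}{the profile} Equation \eqref{hydro} conserves $\nu$, so $\nu(P)=1/|P'|$. For $\Theta=\arccos P(z)$, inequality \eqref{nu} gives $\e^C\leq dz/d\Theta\leq2-\e$. Define $h=dz/d\Theta$. After shortening $I$ by $\e^7/8$ at each end, we cut $h-1$ off and extend it as an odd function. Up to a translation in $z$ and a smaller $\gamma$, we have $W=P$ on $I$.
\end{proof}

\section{Stability of Hydrostatic Flows}\label{s:stab}

\subsection{Scales and Spaces}

Let $q_0$ be large and $\mathsf K_q=\exp\exp\exp\sqrt q$. Define $k_{q_0}=\lceil\mathsf K_{q_0}\rceil(1,0,1)$ and, with $K_q=|k_q|$,
\[
k_{q+1}=n_q\,k_q\times g+\lceil n_qK_q^{-1/4}\rceil k_q,\qquad n_q=\lceil\mathsf K_{q+1}/K_q\rceil.
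\]
Then $K_q\approx\mathsf K_q$. For $q<q_0$ we put $K_q=\mathsf K_q$. At stage $q>q_0$, we write $k,k',k''$ for $k_{q-1},k_q,k_{q+1}$, and $K,K',K''$ for their norms. Primes otherwise refer to stage $q+1$. Set
\[
\e=q^{-2},\quad L=K_{q-3},\quad\delta=K^{-1/20},\quad N=K'/K,\quad\mu=k\cdot g,\quad t_q=-L/\mu,
\]
and let $W_q$ be the profile \eqref{W} for this $\e$. By construction,
\begin{equation}\label{geom}
m(k)\cdot k'=0,\qquad\frac{|k'\cdot g|}{K'}+\frac{|k\cdot k'|}{KK'}\leq C\delta^5,\qquad\frac\mu K\geq\frac1{K_{q-2}}.
\end{equation}
The times $t_q$ increase to $0$. We use four generic sizes, in which $C$ may change from line to line:
\[
M=\exp\exp(q^C),\quad\Lambda=K_{q-3}^{q^C},\quad K^{b+}=K^bK_{q-2}^{q^C},\quad K'^{b+}=K'^bK^{q^C}.
\]
For large $q$, any power $K_j^{q^C}$ with $|j-q|\leq4$ is smaller than any fixed positive power of $K_{j+1}$. Moreover,
\begin{equation}\label{slow}
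\log K''\leq(\log K_{q-3})^{1+o(1)},\qquad M^{\log K'/\log K}\leq K_{q-3}.
\end{equation}
All inequalities below hold provided $q_0$ is large, and $o(1)$ refers to $q\to+\infty$.

Our functions depend on angles $\omega=(\omega_j)_{q_0\leq j\leq q-2}$, $z$ and $\theta$. They are real at real points. Let $\mc S_r$ be the strip
\[
|{\rm Im}\,\omega_j|<r^2,\qquad|{\rm Im}\,z|<r,\qquad|{\rm Im}\,\theta|<r.
\]
For $f$ holomorphic on $\mc S_r$, let $\|f\|_r$ be the supremum of its $H^{q+10}$ norms on the translates of the real torus, and define $\|f\|_r^-$ likewise with $H^{q+9}$. Up to factors $M$, these are algebra norms that control the supremum. Cauchy's inequality reads $\|f\|_{r'}\leq M\|f\|^-_r/(r(r-r'))$ for $r'<r$.

\subsection{A Cauchy-Kovalevskaya Theorem}

\begin{defi}\label{d:ref}
A \textsl{reference flow} is a pair $R(s,\omega,z,\theta)$, $w=e^{\upsilon(s,\omega,z)}$, for $s\in[-L,0]$, such that $R$, $\tilde R/w$, $\upsilon$ and their $s$-derivatives have norms at most $\Lambda$ for some radius $r\geq1/\Lambda$, and such that on the real torus
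\begin{gather*}
\upsilon\leq1,\qquad\upsilon_s\geq\max(0,-\bar R_z)-1/L,\\
\int_{-L}^0\Gamma\,ds\leq\exp(q^C),\qquad\Gamma(s):=\sup_\omega\big(\|\tilde R\|_{C^5(\T^2)}+\|\tilde R\upsilon_z\|_{L^\infty(\T^2)}\big).
\end{gather*}
\end{defi}

We set $|\varrho|_r=\|\bar\varrho\|_r+\|\tilde\varrho/w\|_r$, and similarly $|\varrho|_r^-$. Let $\Psi=\p_\theta^{-1}\tilde R$ and $\mc D=\p_s+\{\Psi,\cdot\}$. The linearization of \eqref{hydro} is $\mc L\varrho=\mc D\varrho+\{\p_\theta^{-1}\tilde\varrho,R\}$. We study
\begin{equation}\label{abstract}
\mc L\varrho=\mc N_1(s,U),\qquad\p_sV=\mc N_2(s,U),\qquad U=(\varrho,V).
\end{equation}
The auxiliary unknown $V$ is measured by weighted sums of the norms $\|\cdot\|_r$ of its components and of their derivatives. Write $\Lambda_r=(\Lambda/r)^C$ and, for a large constant $C_0$,
\[
\varpi(s)=\exp\Big(-C_0\int_{-L}^s\big(\Gamma+\tfrac1L\big)\Big)\geq\frac1M.
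\]

\begin{prop}\label{p:CK}
There is a radius $r_0\geq1/\Lambda$ such that the following holds for $r\leq r_0$ and $\eta\leq1/\Lambda_r$. Assume that $|\mc DR|_{2r}+|U(-L)|_r\leq\eta$ and that, for all $r'\leq r$, the map $\mc N$ is holomorphic on the unit ball of $|\cdot|_{r'}$ with $|\mc N|^-_{r'}\leq\eta$.
\begin{enumerate}[(i)]
\item Problem \eqref{abstract} has a unique analytic solution. It satisfies $|U(s)|_{r\varpi(s)/2}\leq\Lambda_r\eta$ and depends holomorphically on its datum.
\item Let $\lambda\in[\frac14,\frac12]$, $\tau\leq\frac18$ and $|F(s)|_{\lambda r\varpi(s)}\leq\eta'\leq\tau\eta$. If $F$ is added to $\mc N_1$, the solution $U^F$ with the same datum is holomorphic in $F$, and $|U^F-U|_{(\lambda-\tau)r\varpi(s)}\leq\Lambda_r\eta'/\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
We take $r_0$ so small that $r_0L$ times any of the bounds $\Lambda$ attached to the reference flow is small.

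\step{1}{transport} Consider the equation $\mc Df=F$ or, for $f=\tilde f$,
\begin{equation}\label{transp}
\p_sf+\big(\{\Psi,f\}+\tilde R\upsilon_zf\big)^\sim+bf=F,\qquad b\in\{\upsilon_s,\ \upsilon_s+\bar R_z\}.
\end{equation}
Fix $\omega$ and let $\mathsf E=e^{r(s)(|D_z|+|D_\theta|)}$. For a real divergence free field $v$ on $\T^2$, the usual commutator estimate is
\[
|{\rm Re}\langle\mathsf E(v\cdot\nabla f),\mathsf Ef\rangle|\leq Cr\sum_n|n|^2e^{2r|n|}|\hat v(n)|\;\|\mathsf Ef\|^2_{H^{1/2}}.
\]
Here the sum is at most $C(\Gamma+1/L)$, and taking $\omega$ complex adds $\Lambda r^2\|\mathsf Ef\|_{H^{1/2}}^2$. These terms are absorbed if $-\dot r/r\geq C(\Gamma+1/L)$. The terms of order zero cost $C(\Gamma+1/L)\|\mathsf Ef\|^2_{L^2}$, since $b\geq-1/L$ at real points and conjugation by $\mathsf E$ changes them by $O(\Lambda r)$.

Differentiating in $(z,\theta)$ up to order $q+10$ multiplies the growth rate by at most $Cq$. All other commutators have coefficients $O(\Lambda)$ and involve fewer derivatives, or fewer $\omega$-derivatives. By induction, the propagators are bounded by $\Lambda$ in the norms $\|\cdot\|_{r(s)}$. Existence follows by Galerkin approximation.

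\step{2}{the linearized equation} Given $\varrho(s_0)$, solve successively
\[
\mc D\varrho_1=0,\qquad\p_s\xi+\{\Psi,\xi\}^\sim+\bar R_z\xi=\tilde\varrho_1,\qquad\p_s\bar H=\p_z\overline{\Psi\xi},
\]
with data $(\varrho(s_0),0,0)$. Set $H=\bar H+\p_\theta^{-1}\xi$ and $\varrho=\varrho_1-\{H,R\}$. The identity
\[
\p_\theta\mc DH=\mc D\xi+\bar R_z\xi-\{H,R\}
\]
shows that $\mc DH=\p_\theta^{-1}\tilde\varrho$. As $\mc D$ is a derivation for the bracket, $\mc L\varrho=-\{H,\mc DR\}$.

The functions $\tilde\varrho_1/w$ and $\xi/w$ solve \eqref{transp}, with sources $-(\tilde R/w)\p_z\bar\varrho_1$ and $\tilde\varrho_1/w$. Let the radius decrease at the additional relative rate $1/L$, and spend a third of this margin on each of the three $z$-derivatives above. Each then costs $\Lambda_r/(s-s_0)$, while each integration in time gains $s-s_0$. So $\tilde\varrho_1/w=O(\Lambda_r)$, the functions $\xi/w$ and $\bar H$ are $O(\Lambda_r(s-s_0))$, and
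\[
|\varrho(s)|_{r(s)}\leq\Lambda_r|\varrho(s_0)|_{r(s_0)}.
\]
The error $\{H,\mc DR\}$ obeys the same bound with an extra factor $\eta$, and is removed by a Neumann series.

\step{3}{iteration} Let $[\![U]\!]_\lambda=\sup\sigma|U(s)|_{e^{-\sigma}\lambda r\varpi(s)}$, over all $s$ and $0<\sigma\leq1$. As $C_0$ is large, Duhamel's formula at $(s,\sigma)$ only needs the source at $(s',\sigma')$ with $\sigma'=\sigma+(s-s')/L$. On the half ball, $\mc N$ is $C\eta$-Lipschitz. Using Cauchy's inequality between $\sigma'$ and $\sigma'/2$, and $\int\sigma'^{-2}ds'\leq L/\sigma$, we see that the Picard map contracts $[\![\cdot]\!]_\lambda$ by a factor $\Lambda_r\eta\leq1/4$.

Decrease $\lambda$ by $2^{-j}\tau$ at the $j$-th iteration. The $j$-th difference is then at most $C2^{-j}/\tau$ times the first, uniformly on the smaller strips. So the iterates remain in the half ball and converge. For (i) we start from $0$, with $\lambda=1$ and $\tau=1/2$. For (ii) we start from $U$.
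\end{proof}

\section{Growth of One Generation of Fingers}\label{s:growth}

\subsection{The Reference Flow}

\begin{defi}\label{d:host}
A \textsl{host} of order $q$ consists of functions $R_0(\omega,z)$, $c_0(\omega)$, $a_0(\omega)$ and a vector $\zeta_0(\omega)$ such that, for $r=K_{q-3}^{-q^3}$,
\[
\|(R_0,c_0,a_0)\|_r\leq K_{q-3},\qquad\|\zeta_0\|_r\leq K_{q-2}^{q^2}/K,
\]
and, at real points, $|a_0|\leq2$ and $|R_0-c_0-a_0W_q(z)|\leq K_{q-2}^{-1/10}$.
\end{defi}

The host is unstable on $\mc U=\{a_0>\e/5,\ z\in I\}$. We also set $\mc U_0=\{a_0>\e/4,\ {\rm dist}(z,I^c)>\gamma/2\}$.

\begin{prop}\label{p:ref}
For every host, there is a reference flow $(R^*,w)$ which solves \eqref{hydro} exactly, with the following properties.
\begin{enumerate}[(i)]
\item $R^*(0)=c_1+a_1W_{q+1}(\theta)+O(1/K)$ at real points, where $c_1,a_1$ depend on $(\omega,z)$. Up to errors $K_{q-2}^{-1/C}$, we have $0\leq a_1\leq|a_0|$, and $a_1=a_0\mf a(0,z)$ wherever $a_0\geq\e$.
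\item On any real trajectory which meets $\{a_1\geq\e^2\}$, we have $q^{-C}\leq-\bar R^*_z\leq q^C$.
\item $R^*(-L)=R_0+\chi w(-L)B$ with $\bar B=0$ and $\chi=\chi(\omega,z)$. On a strip of radius $1/\Lambda$,
\[
|B|\leq\Lambda,\quad|w(-L)|\leq e^{-L^{2/3}},\quad|\chi|\leq1,\quad|\log\chi|\leq K^4,
\]
and $|\chi|\leq\exp(-K^{5/2})$ above the complement of $\mc U_0$.
\end{enumerate}
\end{prop}

\begin{proof}
\step{1}{an approximate flow} Take a cut-off $\Upsilon(a_0)$, equal to $0$ for $a_0\geq\e$ and to $L$ for $a_0\leq\e/2$. Take $\chi_0(a_0)$ equal to $1$ for $a_0\geq\e/2$ and to $0$ for $a_0\leq\e/3$. Take $\chi_1$ supported in $\mc U$ and equal to $1$ on $\mc U_0$. With $\sigma=a_0s-\Upsilon$, set
\begin{gather*}
c^\circ=R_0+\chi_0a_0\big(\mf c(\sigma,z)-W_q(z)\big),\qquad a^\circ=\chi_0a_0\,\mf a(\sigma,z),\\
\upsilon_s=-\chi_1a_0\mf c_z(\sigma,z)+(1-\chi_1)(1+\sup|c^\circ_z|),\qquad\upsilon(0)=0,
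\end{gather*}
where $\mf a$ and $\mf c-W_q$ are extended by zero outside $I$. Then $a^\circ=e^\upsilon b$ with $b=a^\circ(0)$, and $\upsilon_s\geq\e\gamma/5$. On $\mc U$, we have $\sigma\leq-L$ wherever $\chi_0\neq1$. Hence, by Lemma \ref{l:lines}, $c^\circ_z=a_0\mf c_z(\sigma,z)$ on $\mc U$ and $(c^\circ,a^\circ)$ solves \eqref{toda}, both up to $K_{q-2}^{-1/C}$. The second equation of \eqref{toda} holds to this accuracy even after division by $e^\upsilon$.

Replace $c^\circ$, $b$ and $\upsilon$ by their Fourier truncations from Lemma \ref{l:trunc}. By Proposition \ref{p:toda}, $R^\circ=c^\circ+wb\cos\theta$ is a reference flow, and by Lemma \ref{l:lines} its error is $|\mc DR^\circ|_{1/\Lambda}\leq K_{q-2}^{-1/C}$.

Let $f$ be the truncation of a cut-off with values in $[-3,3]$, equal to $-3$ on the support of $a^\circ$ and to $3$ outside $\mc U_0$. The function $\chi=\exp(-K^f)$ satisfies (iii) as soon as $|{\rm Im}f|\log K\leq1$. Moreover $(1-\chi)b=O(1/K)$ at real points.

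\step{2}{an exact flow} We solve \eqref{hydro} with datum $R_0+\chi wb\cos\theta$ at $s=-L$. The nonlinearity is quadratic, so Proposition \ref{p:CK} applies to $R-R^\circ$ divided by the square root of the errors above. The solution is within $K_{q-2}^{-1/C}$ of $R^\circ$ in the norm $|\cdot|_{1/\Lambda}$. It has the form $c+a\cos\theta$, because \eqref{toda} has local analytic solutions and analytic solutions of \eqref{hydro} are unique. We put $(c_1,a_1)=(c,a)(0)$.

\step{3}{changing the profile} Let $h(s,\omega,z,\Theta)$ be transported by the field $(a\cos\Theta,-a_z\sin\Theta)$, and equal at $s=0$ to the truncation of the function $h$ that defines $W_{q+1}$. By symmetry, $h-1$ remains odd in $\Theta$. Define
\[
R^*=c+a\cos\Theta,\qquad\theta=\Theta+\p_\Theta^{-1}(h-1)+\theta_0(s,\omega,z).
\]
Then $\bar R^*=c$. In the variables $(z,\theta)$, the flow transports $R^*$, preserves $dz\,d\theta=h\,dz\,d\Theta$ and has $\dot z=\tilde R^*$. We choose $\theta_0$, with $\theta_0(0)=0$, so that $\dot\theta$ has mean zero. Then $R^*$ solves \eqref{hydro}.

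We have $\int\|a\|_{C^2_z}\,ds\leq q^C$ and $\int\|a\|_{C^9_z}\,ds\leq\exp(q^C)$. So the change of variables and its inverse are bounded by $\exp(q^C)$ in $C^5(\T^2)$, and extend to a strip of radius $1/\Lambda$. Thus $(R^*,w)$ is a reference flow satisfying (i) and (iii), with $B=b\cos\Theta$.

Finally, a trajectory as in (ii) has $a_0\geq\e/3$. It cannot leave $I$, near whose ends $|\dot z|\leq K_{q-2}^{-1/C}$. This gives (ii).
\end{proof}

\subsection{The Lifted System}

We look for a density $\rho(t,x)=R(s,\omega,z,\theta)$, where
\begin{equation}\label{eval}
\begin{gathered}
s=\mu t,\qquad x=y+\zeta(s,\omega),\\
\omega_j=k_j\cdot y,\qquad z=k\cdot y,\qquad\theta=k'\cdot y+N\psi(s,\omega,z).
\end{gathered}
\end{equation}
Set $D_0=\sum k_j\p_{\omega_j}$, $D=D_0+k\p_z$, $A=({\rm Id}+D_0\otimes\zeta)^{-1}$, $\kappa=Ak$ and $\kappa'=A(k'+ND\psi)$. The physical gradient becomes
\[
\nabla=\bar\nabla+\kappa'\p_\theta,\qquad\bar\nabla=AD=AD_0+\kappa\p_z.
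\]
The unknown is $U=(\delta^{-3}(R-R^*),\psi,\zeta)$, with the norm
\begin{gather*}
|U|_r=\delta^{-3}|R-R^*|_r+\delta^{-2}[\psi]_r+K^{1/2}\|(\zeta,\p_\omega\zeta)\|_r,\\
[\psi]_r=\|\psi_z\|_r+K^{-1/2}\|(\psi,\p_\omega\psi)\|_r.
\end{gather*}
On the unit ball, $A={\rm Id}+O(K^{-1/2+})$ and $\kappa'=k'+O(M\delta^2K')$. We define the velocity $u=\bar u+\tilde u$ on this ball.

\medskip

\textbf{The mean velocity.} Let $\mc Q$ be the multiplier $\xi\otimes\xi/|\xi|^2$, where $i\xi$ is the symbol of $D$, with value $0$ if $\xi=0$. Put $J=\det A^{-1}$. We set $\bar u=\bar Rg-AZ$, where $Z$ solves
\[
Z=\mc Q\big(JA^T\bar Rg+({\rm Id}-JA^TA)Z\big).
\]
By a Neumann series, $\bar u$ is a bounded holomorphic function of $(\bar R,A)$ for $\|\cdot\|_r$. By Piola's identity, it is exactly the Darcy velocity of $\bar R$. Write $\bar u=u_0+u_1$, where $u_0$ is the mean in $z$, and let $R_1$ be $\bar R$ minus its mean in $z$. The relations $\bar\nabla\cdot u_1=0$ and $\bar\nabla\times(u_1-R_1g)=0$ give
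\begin{equation}\label{u1}
\|u_1-m(\kappa)R_1\|_r^-\leq K^{-1+}.
\end{equation}

\textbf{The oscillating velocity.} Let $\Pi$ be the truncation to frequencies at most $\delta^4N$, and $\nabla^\flat=\kappa'\p_\theta+w\Pi w^{-1}\bar\nabla$. The second operator has norm at most $\Lambda\delta^4K'$ for $\|w^{-1}\cdot\|_r$. So the equations $\tilde u=\tilde Rg-\nabla^\flat\tilde p$ and $\nabla^\flat\cdot\tilde u=0$ are solved by a Neumann series for $\p_\theta\tilde p$, and
\begin{equation}\label{ut}
|\tilde u-m(\kappa')\tilde R|_r\leq\Lambda\delta^4,\qquad|\tilde u-m(\kappa')\tilde R|^-_r\leq\Lambda/N.
\end{equation}

The \textsl{lifted system} is
\begin{equation}\label{lift}
\begin{cases}
\mu\p_sR+(u_1+\tilde u)\cdot\bar\nabla R-(\p_\theta^{-1}\bar\nabla\cdot\tilde u)\,\p_\theta R=0\\
N\mu\p_s\psi=-u_1\cdot\kappa'\\
\mu\p_s\zeta=u_0.
\end{cases}
\end{equation}
By the last two equations, the physical derivative $\p_t+u\cdot\nabla$ is
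\begin{equation}\label{Dt}
D_t=\mu\p_s+(u_1+\tilde u)\cdot\bar\nabla+(\kappa'\cdot\tilde u)\p_\theta.
\end{equation}
So \eqref{lift} differs from \eqref{IPM} only through $\nabla-\nabla^\flat$. For a solution with radius $r\geq1/K^{0+}$, the errors in transport, in Darcy's law and in incompressibility are, at real points and with any fixed number of derivatives, at most
\begin{equation}\label{truncerr}
\exp(-\delta^4N/K^{0+}).
\end{equation}

\begin{lemma}\label{l:form}
System \eqref{lift} has the form \eqref{abstract} around $R^*$, with $\eta=\delta K^{0+}$.
\end{lemma}

\begin{proof}
On the unit ball, \eqref{geom} gives
\[
\frac{\kappa\cdot m(\kappa')}\mu=\frac{\kappa_3}\mu-\frac{\kappa'_3\,(\kappa\cdot\kappa')}{\mu\,\kappa'\cdot\kappa'}=1+O(\delta^4K^{0+}),
\]
since both factors of the numerator are small. So $|\mu^{-1}\kappa\cdot\tilde u-\tilde R|_r\leq\delta^4K^{0+}$. The terms that contain $\mu^{-1}D_0$ are $O(K^{-1+})$, and so is $\mu^{-1}\kappa\cdot u_1$ by \eqref{u1}. The first equation is thus \eqref{hydro} up to $\delta^4K^{0+}$ in $|\cdot|_r^-$. The part quadratic in $R-R^*$ is $O(\Lambda\delta^6)$.

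Next, apply \eqref{u1} to $(R^*,A={\rm Id})$ on a larger strip. By Lipschitz dependence, $\|u_1-m(k)R_1^*\|_r\leq\Lambda\delta^3$. As $m(k)$ is orthogonal to $k$ and $k'$, we have $m(k)\cdot\kappa'=O(K^{-1/2+}K')$. Hence $\|\p_s\psi\|_r\leq\delta^3K^{0+}$. Finally $\|\p_s\zeta\|_r\leq K^{-1+}$. It remains to multiply by the weights $\delta^{-3}$, $\delta^{-2}$ and $K^{1/2}$.
\end{proof}

\subsection{Straightening the Fingers}

The phase of the fingers is $\theta=k'\cdot x+\varphi$, with $\varphi=N\psi-k'\cdot\zeta$. We choose the initial phase so that $\varphi(0)$ is small compared to $N$.

\begin{prop}\label{p:shoot}
There is a $\psi_0$ with $[\psi_0]_{1/\Lambda}\leq K^{-1/2+}$ such that the following holds. Call a datum at $s=-L$ \emph{admissible} if it is within $K^{q^{3/2}}/K'$ of the \emph{ideal datum} $(R^*(-L),\psi_0,\zeta_0)$ in the norm $|\cdot|_{1/\Lambda}$. For such a datum, \eqref{lift} has a solution on $[-L,0]$ and, on a strip of radius $1/\Lambda$,
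\begin{equation}\label{sol}
\begin{gathered}
|R-R^*|\leq\delta^3,\qquad|\zeta|\leq\Lambda K_{q-2}^{q^2}/K,\qquad|\varphi(0)|\leq K^{q^{3/2}},\\
|\kappa'-k'|/K'\leq K'^{-1+}+K^{-1/2+}|s|.
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{l:form} and Proposition \ref{p:CK}, the solution exists whenever $[\psi_0]_r\leq\delta^3$. By \eqref{u1} and Cauchy's inequality, it satisfies $\p_s\psi=O(K^{-1/2+})$. Also $\p_s\zeta=O(\Lambda/\mu)$. So the holomorphic map
\[
\mc T:\psi_0\longmapsto\psi_0-\varphi(0)/N
\]
sends the ball $[\psi_0]_r\leq\delta^3$ into the ball $[\,\cdot\,]_{r/M}\leq K^{-1/2+}$. It is therefore $K^{-1/4}$-Lipschitz on the half ball. Iterate it $\lceil8\log K'/\log K\rceil$ times from $0$. By \eqref{slow}, the radius remains larger than $1/\Lambda$, and we reach $[\varphi(0)/N]\leq K'^{-2}$.

For admissible data, the bound on $\varphi(0)$ follows from Lipschitz dependence. The last bound follows from $\kappa'=k'+\bar\nabla\varphi$ and $\p_s\kappa'=O(K^{-1/2+}K')$.
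\end{proof}

\subsection{The Next Host}\label{ss:next}

We stop at $s_1=\mu t_{q+1}$, for which $|s_1|\leq K^{0+}/(\delta^5N)$. At that time $|\varphi|\leq2K^{q^{3/2}}$. Set $\zeta_0'=-\varphi k'/K'^2$ and $y'=x-\zeta_0'$, so that $z':=k'\cdot y'=\theta$. The new angles $\omega'=(k_j\cdot y')_{j<q}$ are
\begin{equation}\label{newvar}
\omega'=(\omega,z)+\big(k_j\cdot(\zeta-\zeta_0')\big)_{j<q}.
\end{equation}
Up to $O(K^{-1/2})$, this is the shear $z\mapsto z+k\cdot\zeta(\omega)$, whose slope is at most $\Lambda K_{q-2}^{q^2}$. It is thus invertible on the strip of Definition \ref{d:host} at order $q+1$. In these variables, $(R(s_1),c_1,a_1,\zeta_0')$ is a host of order $q+1$ by Propositions \ref{p:ref} and \ref{p:shoot}, provided $|a_1|\leq2$. Note that $\Lambda\leq K_{q-2}$, so the exponents hidden in $\Lambda$ do not accumulate from stage to stage.

Let $\mc V_q$ be the mean of $a_0^2$ over $y\in\T^3$. The map $y\mapsto y'$ has Jacobian $1+O(K^{-1/2})$. Functions of $\omega$ have $y$-gradients $O(K^{0+})$, so one integration by parts lets us average in $z=k\cdot y$. Propositions \ref{p:toda}(i) and \ref{p:ref}(i) then give
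\begin{equation}\label{var}
\mc V_{q+1}\geq\mc V_q-Cq^{-2},\qquad\sup|a_1|\leq\sup|a_0|+q^{-2}.
\end{equation}

\section{Seeding the Next Generation}\label{s:seed}

At time $t_{q+1}$ we have a host, but not yet the small oscillation that its ideal datum requires. We now make that oscillation grow during stage $q$. Set $J_q=\delta^{9/2}N$.

\begin{prop}\label{p:seed}
Let $\rho_q$ be the function on $\T^3$ given by an admissible datum of order $q$. There is an admissible datum $\rho_{q+1}$ for the next host and a function $\rho^a$ on $[t_q,t_{q+1}]\times\T^3$, with error $f$, such that for every $j$ and all $q\geq q(j)$,
\begin{gather*}
\|\rho^a\|_{L^\infty(H^j)}\leq K''^{C_j},\qquad\int_{t_q}^{t_{q+1}}\|\nabla^2p^a\|_{L^\infty}\,dt=o(J_q),\\
\|f\|_{L^\infty(H^j)}+\|\rho^a(t_{q+1})-\rho_{q+1}\|_{H^j}\leq e^{-2J_q},\qquad\|\rho^a(t_q)-\rho_q\|_{H^j}\leq e^{-2J_{q-1}}.
\end{gather*}
\end{prop}

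\begin{proof}
Let $U$ be the solution from Proposition \ref{p:shoot}. By \eqref{newvar}, the objects $\chi',w',B',\psi_0',\mc U'$ of stage $q+1$ may be expressed in the variables $(\omega,z,\theta)$ and one new angle $\vartheta$, with $w'$ taken at time $-L'$. They are holomorphic on a strip of radius $1/K^{0+}$. Fix a radius $r=1/K^{0+}$ which is smaller by a factor $K_{q-2}$.

Let $\Phi_{s,s'}$ be the complex flow of $\mu^{-1}D_t$, and $\Phi=\Phi_{s,s_1}$. By the proof of Lemma \ref{l:form}, its field is that of $R^*$ up to $O(\delta^2)$, and its $\omega$-components are $O(K^{-1+})$. So its derivatives are $O(\Lambda)$, and the family of strips $\mc S_{\lambda r\varpi(s)}$ is invariant backward in time. Let $\Omega_s$ be the set of points of $\mc S_{r\varpi(s)/2}$ such that ${\rm Re}\,\Phi\in\mc U'$. We work on $\Omega_s$ and write
\[
\ell=s_1-s,\qquad\ell_*=\min(\ell,1),\qquad e=k''/K''.
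\]

\step{1}{the phase} The ideal datum has phase $k''\cdot x+N'\phi_1$, where $\phi_1=\psi_0'-K'e\cdot\zeta_0'$. The derivatives of $\phi_1$ are $O(K'^{0+})$, and $\p_\theta\phi_1=O(K'^{-1/2+})$. The solution of $D_t\phi=0$ with this final value is
\[
\phi=k''\cdot x+\frac{K''}\mu\,\Xi+N'\phi_1\circ\Phi,\qquad\Xi=\int_s^{s_1}(e\cdot u)\circ\Phi_{s,s'}\,ds'.
\]
Thus $\xi:=\nabla\phi/K''$ satisfies
\begin{equation}\label{xi}
\xi=e+n\frac{\kappa'}{K'}+O(K^{0+}\ell+K'^{-1+}),\qquad n=\frac{K'}\mu\p_\theta\Xi+\p_\theta(\phi_1\circ\Phi).
\end{equation}
We must rule out complex zeros of $\xi\cdot\xi$. We claim that, for a \textsl{real} number $n_0$,
\begin{equation}\label{n}
n=n_0(1+o(1))+o(1),\qquad N\ell_*^2/\Lambda\leq|n_0|\leq\Lambda N\ell_*^2.
\end{equation}

Up to $O(\delta^5)$, the vector $-e$ is the direction of the horizontal part of $k$. So $\beta:=e\cdot m(k)\approx\mu/K$. By \eqref{u1}, \eqref{ut}, \eqref{sol} and $e\cdot m(k')=0$,
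\[
\p_z(e\cdot\bar u)=\beta\bar R_z^*+O(\delta^2),\qquad e\cdot\tilde u=O(K'^{-1+}+K^{-1/2+}\ell).
\]
Our trajectory stays within $\Lambda r$ of the real trajectory of $R^*$ that ends at ${\rm Re}\,\Phi$. Along the latter, let $G=-\bar R^*_z$ and $Y(s')=\p z(s')/\p\theta(s)$. By the variational equation, the $z$-component of $\p_\theta\Phi_{s,s'}$ is $Y+O(\Lambda r\ell_*)$, and its $\omega$-components are $O(K^{-1+}\ell_*)$. Therefore
\begin{equation}\label{Xi}
\p_\theta\Xi=-\beta\Big(\int_s^{s_1}GY\,ds'+O(\Lambda r\ell_*^2)\Big)+O(K'^{-1+}\ell_*).
\end{equation}
Proposition \ref{p:ref} gives $q^{-C}\leq G\leq q^C$ and $R^*_\theta(s_1)\leq-q^{-C}$. Along the trajectory, $\dot R^*_\theta=GR^*_\theta$. Since $\dot z=R^*-\bar R^*$ and $R^*$ is transported, we also have $\dot Y=R^*_\theta(s)+GY$. Hence
\[
Y(s')=R^*_\theta(s')\int_s^{s'}\exp\Big(-\int_s^{s''}G\Big)ds''.
\]
This has a constant sign, and $|Y|\geq\ell_*/M$ for $s'\geq s_1-\ell_*/2$. So the integral in \eqref{Xi} has modulus between $\ell_*^2/M$ and $\Lambda\ell_*^2$, and we let $n_0$ be its contribution to $n$. The remaining error in $n$ is $o(|n_0|)+O(K'^{0+}\ell_*+K'^{-1/2+})$. The last term is $o(1)$ if $\ell\leq K'^{-2/5}$, and $o(|n_0|)$ otherwise. This proves \eqref{n}. As $e\cdot\kappa'=o(K')$, we conclude that
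\begin{equation}\label{ell}
\xi\cdot\xi=(1+n_0^2)(1+o(1)).
\end{equation}

\step{2}{the amplitude} Define $\mc A$ by $D_t\mc A=-\mc A\,m(\xi)\cdot\nabla R$ and $\mc A(s_1)=\chi'w'$. Since $D_t\xi_i=-\xi_j\nabla_iu_j$, we have, with $v=Rg-u$,
\begin{equation}\label{ray}
\begin{split}
D_t\log\big(\mc A\sqrt{\xi\cdot\xi}\big)&=-\nabla_3R+\frac{\xi_i\xi_j\nabla_iv_j}{\xi\cdot\xi}\\
&=-\kappa_3'R_\theta\,\frac{(\xi\times\kappa')\cdot(\xi\times\kappa')}{(\xi\cdot\xi)(\kappa'\cdot\kappa')}+O(K^{1+}),
\end{split}
\end{equation}
by \eqref{ut}. The remainder has time integral $O(K^{0+}\ell)$. For $\ell\leq K'^{-2/5}$, the main term is
\[
\frac{\mu'|R^*_\theta(s_1)|}{1+n_0^2}(1+o(1)).
\]
Its real part is positive, and its time integral over $\ell\leq K'^{-1/2}$ is at least $K'^{1/2}/K^2$. For $\ell\geq K'^{-2/5}$, \eqref{xi} and \eqref{n} bound the integral of its modulus by $K'^{-1+}\int\ell_*^{-4}d\ell\leq K'^{1/5+}$. Therefore
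\begin{equation}\label{amp}
|\mc A|\leq2|\chi'w'|\circ\Phi,\qquad|\mc A(-L)|\leq\exp(-K'^{2/5}),\qquad|\log\mc A|\leq K'^C.
\end{equation}

\step{3}{corrections to all orders} We use three unknowns. The first is a source $F(s,\omega,z,\theta)$, placed on the right of the first equation of \eqref{lift}. The others are functions $B,Q$ on $\Omega_s$, which also depend holomorphically on $\vartheta$ and have mean zero in $\vartheta$. With $B^0=B'\circ\Phi$, we let them vary in the ball
\begin{equation}\label{ball}
|F|\leq e^{-\sqrt{L'}},\qquad|B-B^0|\leq1,\qquad|Q|\leq K''^{-1/2}.
\end{equation}
In each estimate we shrink the strips by a relative amount $\tau=K'^{-3}$, and $\mc U'$ by $\tau$. The domains remain invariant backward in time, and a derivative costs $K'^C$. We write $\eta_*=K'^C/K''$.

Since $|w|\geq e^{-\Lambda}$ and $\Lambda+\log K''=o(\sqrt{L'})$, Proposition \ref{p:CK}(ii) gives $|U^F-U|\leq K''^{-3}$. From now on $R$, $u$, $\nabla$ and $D_t$ refer to $U^F$, while $\phi-k''\cdot x$, $\xi$ and $\mc A$ are unchanged. We note $D_t^0$ the former $D_t$. Set $\hat\nabla=\nabla+\nabla\phi\,\p_\vartheta$ and $\hat D_t=D_t+(D_t\phi)\p_\vartheta$, and
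\[
\hat R=\mc AB,\qquad\hat p=\frac{\mc A}{K''}\Big(\frac{\xi_3}{\xi\cdot\xi}\p_\vartheta^{-1}B+Q\Big),\qquad\hat u=\hat Rg-\hat\nabla\hat p.
\]
By \eqref{ell} and \eqref{amp}, $\hat u=\mc A\big(m(\xi)B-\xi Q_\vartheta+O(\eta_*)\big)$ and $|\mc A|\leq2\exp(-L'^{2/3})$. Using the equations for $\phi$ and $\mc A$, we find
\begin{align*}
\hat\nabla\cdot\hat u&=K''\mc A\,\big(\mc G_1-(\xi\cdot\xi)Q_{\vartheta\vartheta}\big),\\
\hat D_t\hat R+\hat u\cdot\hat\nabla(R+\hat R)&=\mc A\,(D_t^0B-\mc G_2)+\mc G_3.
\end{align*}
Here $\mc G_3$ is the $\vartheta$-mean of $\hat u\cdot\hat\nabla\hat R$, and $\mc G_1,\mc G_2$ have mean zero. None of them contains a time derivative, and
\[
\mc G_1=O(\eta_*),\qquad\mc G_2=O(\eta_*+K'^C\sup|Q|),\qquad\mc G_3=O(K''^2|\mc A|^2).
\]
Let $\chi_2$ be the composition with $\Phi$ of a cut-off that is supported in $\mc U'$ and equal to $1$ near $\overline{\mc U_0'}$. By \eqref{amp}, Lemma \ref{l:ext} applies to $\mc G_3$ and $\chi_2$, and provides an extension $\mc X\mc G_3$ to the whole strip. Define a new triple by
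\begin{gather*}
F^{\rm new}=-\mc X\mc G_3,\qquad Q^{\rm new}=(\xi\cdot\xi)^{-1}\p_\vartheta^{-2}\mc G_1,\\
D_t^0B^{\rm new}=\mc G_2,\qquad B^{\rm new}(-L)=B^0(-L).
\end{gather*}
This map is holomorphic, and sends the ball \eqref{ball} into the ball ten times smaller, on a domain shrunk by $C\tau$. By Lemma \ref{l:lines}, it halves distances on the half ball. We iterate it $\lceil K'^2\rceil$ times from the center, which shrinks the domains by $O(1/K')$ in all. The resulting triple satisfies $|B-B^0|\leq\eta_*$, and solves the three fixed point equations up to $2^{-K'^2}K''^C$.

\step{4}{conclusion} Let $\rho^a$ be $R+\chi_2\hat R$, evaluated at \eqref{eval} and at $\vartheta=\phi$. Together with the velocity $u+\chi_2\hat u$, it solves the three equations of \eqref{IPM} up to \eqref{truncerr} and terms $O(K''^{C_j}e^{-K'})$. Applying $\P$ to Darcy's law, we obtain the bound on $f$. The bound at $t_q$ follows from \eqref{amp}, since $J_{q-1}\leq K$.

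By \eqref{geom} and \eqref{sol}, $|\p_3\rho^a|\leq\Lambda\delta^5K'$. We have $\Delta p^a=\p_3\rho^a$, so the logarithmic Calder\'on-Zygmund inequality and $|t_q|\leq K^{-1+}$ give
\[
\int\|\nabla^2p^a\|_{L^\infty}\,dt\leq\delta^5NK^{0+}=o(J_q).
\]

At $s=s_1$, we replace $\chi_2\hat R$ by
\[
w'\big(\chi'B'+\mc X(\chi'(B-B'))\big).
\]
By Lemma \ref{l:ext}, this changes $\rho^a$ by $O(K''^{C_j}e^{-K'})$. We perform the change of variables \eqref{newvar} with $U^F$ in place of $U$, which affects $R$, $\psi$ and $\zeta$ by $O(K''^{-2})$ in the norm of stage $q+1$. The resulting datum is within $K'^{Cq}/K''$ of the ideal one, on a strip of radius $1/K^{0+}$. It is therefore admissible at order $q+1$.
\end{proof}

\section{Proof of the Main Results}\label{s:end}

\begin{proof}[Proof (of Theorem \ref{t:main})]
\step{1}{approximate solutions} At order $q_1=q_0+1$ there is no angle $\omega$. We take $a_0=1$, $c_0=0$, $\zeta_0=0$, the truncation of $W_{q_1}$ as $R_0$, and the ideal datum. Proposition \ref{p:seed} then provides functions $\rho^a_q$ on all the intervals $[t_q,t_{q+1}]$. By \eqref{var}, the bound $|a_0|\leq2$ persists and $\mc V_q\geq1-C/q_0$.

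\step{2}{an exact solution} Let $\rho^{(n)}$ solve \eqref{IPM} backward from $\rho_n^a(t_{n+1})$. Fix $j\geq4$ and suppose that
\[
\|\rho^{(n)}(t_{q+1})-\rho^a_q(t_{q+1})\|_{H^j}\leq e^{-J_q}.
\]
If $q$ is large in terms of $j$, Proposition \ref{p:exact} applies with $\log E=o(J_q)$. It bounds the difference by $e^{-J_q/2}$ on $[t_q,t_{q+1}]$. Adding the two jumps at $t_q$, we recover the same hypothesis with $q-1$ in place of $q$.

For $j=4$ and $q_0$ large, this applies to all $q\geq q_1$. A subsequence of $(\rho^{(n)})$ thus converges to a solution $\rho\in L^\infty_{\rm loc}([t_{q_1},0[\,;H^4)$. For each $j$, it lies in $H^j$ at times close to $0$, hence at all times by propagation of regularity. So $\rho$ is smooth on $[t_{q_1},0[$.

\step{3}{mixing} As $\rho$ is bounded and $\p_t\rho\in L^\infty(H^{-1})$, it has a weak limit $\rho_*$ as $t\to0^-$. At time $t_q$, we have
\[
\rho=c_0+a_0W_q(k\cdot y)+o(1)
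\]
uniformly, where $y=x+o(1)$ has Jacobian $1+o(1)$, and $c_0,a_0$ have gradients $O(K^{0+})$. Averaging in $k\cdot y$, we see that $\rho(t_q)-c_0\rightharpoonup0$ and, for the normalized measure,
\[
\|\rho(t_q)\|_{L^2}^2=\|c_0\|_{L^2}^2+\tfrac12\mc V_q+o(1).
\]
The left side does not depend on $q$. At $q=q_1$, it equals $\frac12+O(1/q_0)$. Hence $\|\rho_*\|^2_{L^2}\leq\liminf\|c_0\|^2_{L^2}\leq C/q_0$. We take $q_0$ large, and use the symmetry $\rho\mapsto\lambda\rho(\lambda t+t_{q_1})$ with $\lambda=|t_{q_1}|$ to normalize the time interval.
\end{proof}

\begin{proof}[Proof (of Corollary \ref{c:main})]
Point (i) is the case $T_n={\rm Id}$, $\nu_n=0$ of (ii). Test the equation for $\rho_n$ against the smooth solution $\rho$ and use the $L^2$ bound. For $t<1$, we get
\[
\tfrac12\|(\rho_n-\rho)(t)\|^2_{L^2}\leq\int_0^t\Big(\|\nabla\rho\|_{L^\infty}\|\rho_n-\rho\|_{L^2}\|u_n-u\|_{L^2}+\nu_n\|\rho_{\rm in}\|_{L^2}\|\Delta\rho\|_{L^2}\Big).
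\]
Since $\|u_n-u\|_{L^2}\leq C\|\rho_n-\rho\|_{L^2}+\|(T_n-{\rm Id})u\|_{L^2}$, Gr\"onwall's lemma gives $\rho_n(t)\to\rho(t)$ in $L^2$. The $\rho_n$ are uniformly Lipschitz in time with values in $H^{-d-2}$, so $\rho_n(1)\rightharpoonup\rho_*$. A limit in $C^0([0,1];L^2)$ would then have a discontinuous norm at $t=1$, which is impossible.
\end{proof}

\appendix

\section{Appendix: Three Lemmas on Holomorphic Functions}

\begin{lemma}\label{l:trunc}
Assume that $\|f\|_{C^j}\leq\Lambda_0^{j+1}\exp((jq)^C)$ for all $j\geq1$, with $K_{q-3}\leq\Lambda_0\leq\Lambda$. Then the truncation of $f$ to frequencies at most $\Lambda_0^2$ is within $1/K'$ of $f$ in $C^9$, and has norm at most $\Lambda$ on a strip of radius $1/\Lambda$.
\end{lemma}

\begin{proof}
The tail of the Fourier series is at most $\Lambda_0^{-j+Cq}\exp((jq)^C)$. Take $j\approx(\log K_{q-3})^{1/C}/q$ and use \eqref{slow}.
\end{proof}

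\begin{lemma}\label{l:lines}
A holomorphic function bounded by $\Lambda$ on $\mc S_r$ and by $\eta\leq\Lambda$ at real points is bounded by $\sqrt{\Lambda\eta}$ on $\mc S_{r/2}$. A holomorphic map between Banach spaces that is bounded by $\eta$ on the unit ball is $2\eta$-Lipschitz on the half ball.
\end{lemma}

These are the three lines theorem and Cauchy's inequality.

\begin{lemma}\label{l:ext}
Let $r\geq1/K$, and let $\chi_2$ be a cut-off with $\|\chi_2\|_{C^{2q}}\leq K$. Let $f$ be holomorphic and bounded by $\eta\leq1$ on the part of $\mc S_r$ above the $1/K$-neighborhood of ${\rm supp}\,\chi_2$. Assume that $|f|\leq e^{-K'^2}$ above the same neighborhood of ${\rm supp}\,\p\chi_2$. Let $\mc Xf$ be the truncation of $\chi_2f$ to frequencies at most $K'^{3/2}$. Then
\[
\|\mc Xf\|_r\leq K'^{Cq}\eta+e^{-K'},\qquad\|\mc Xf-\chi_2f\|_{C^j}\leq e^{-K'}\quad\text{for }j\leq q/2.
\]
\end{lemma}

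\begin{proof}
The derivative in $b$ of $\int\chi_2(x)f(x+ib)e^{-in\cdot(x+ib)}dx$ involves only $f\,\p\chi_2$, after an integration by parts. Moving $b$ to the appropriate corner of the strip gives
\[
|\widehat{\chi_2f}(n)|\leq\eta\,e^{-r^2|n_\omega|_1-r|n_z|-r|n_\theta|}+Ke^{-K'^2}.
\]
Summing over $|n|\leq K'^{3/2}$ proves the first inequality. For the second, apply the same bound on $\mc S_{r/2}$ to the derivatives of $\chi_2f$ of order $j+q+5$, and sum over $|n|>K'^{3/2}$.
\end{proof}

\end{document}
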